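\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
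\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}

\title[Absolute constants in the Lang--Vojta inequality]{Absolute constants in the Lang--Vojta inequality\\ for surfaces dominating $\G_m^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a ramified cover of $\G_m^2$ of log general type over a function field, we bound the log canonical height of algebraic points by $48$ times the Euler characteristic, up to a bounded term and outside a proper closed subset. Nothing is assumed on the ramification. For covers defined over the constant field we can replace $48$ by $33$, and the curves violating the inequality have total degree at most an absolute multiple of the volume. These bounds are optimal up to absolute factors. They follow from similar bounds for all minimal surfaces of general type.
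\end{abstract}

\maketitle

\section{Introduction}

Over function fields, the Lang--Vojta conjecture asks that the degree of a curve on a variety of log general type be bounded linearly by its Euler characteristic. Corvaja and Zannier proved this for the complement of a conic and two lines in $\PP^2$ \cite{CZ1}, and then for ramified covers of $\G_m^2$ defined over the constant field \cite{CZ2}. Nonsplit versions are due to Turchet \cite{Tu} and to Capuano and Turchet \cite{CT}, and covers of $\G_m^n$ were treated by Guo, Nguyen, Sun and Wang \cite{GNSW}. In these theorems on covers, the branch divisor has to avoid the torus fixed points, and the coefficient of the Euler characteristic depends on the cover.

\medskip
The purpose of this article is to show that this coefficient is an absolute constant, once degrees are measured by the log canonical class. Let $\kappa$ be an algebraically closed field of characteristic $0$ and $\cC$ a nonsingular projective curve over $\kappa$. We call $(X,D)$ a \emph{cover of log general type} if $X$ is a smooth projective geometrically connected surface, $D$ is a simple normal crossings divisor, $K_X+D$ is big, and there is a finite morphism $\pi\colon X\setminus D\to\G_m^2$. We write $P$ for the positive part in the Zariski decomposition of $K_X+D$. Thus $P^2=\vol(K_X+D)$, and $P=K_X+D$ when this divisor is nef. The height $h_P$, the discriminant $d$ and the truncated counting function $N^{(1)}_D$ are recalled in Section \ref{sec:setting}.

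\begin{thmx}\label{th:A}
Let $(X,D)$ be a cover of log general type over $\kappa(\cC)$. There are a proper closed subset $Z\supseteq D$ of $X$ and a constant $c$ such that every algebraic point $x\notin Z$, of any degree, satisfies
\[
h_P(x)\le 48\,\bigl(d(x)+N^{(1)}_D(x)\bigr)+c .
\]
\end{thmx}

In particular, a section $\sigma$ of a model $(\cX,\cD)$ that is not contained in $Z$ and has $\supp\sigma^*\cD\subseteq S$ has height at most $48(2g(\cC)-2+\#S)+c$, with $c$ independent of $S$. Since $P$ is big, this gives the bound of \cite[Theorem A]{CT} outside a proper closed subset, without the hypothesis on the ramification. A bound for heights does need such a subset, since $X\setminus D$ may contain a copy of $\G_m$.

In the split case we also control the exceptional set. For an integral curve $\Gamma\not\subseteq D$ with normalization $f\colon\widetilde\Gamma\to X$, let $g(\Gamma)$ be the genus of $\widetilde\Gamma$ and put $\chi(\Gamma)=2g(\Gamma)-2+\#f^{-1}(D)$.

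\begin{thmx}\label{th:B}
There is an effectively computable absolute constant $B$ such that, for every cover of log general type $(X,D)$ over $\kappa$,
\[
\sum_{\Gamma\,:\;P\cdot\Gamma>33\chi(\Gamma)}P\cdot\Gamma\ \le\ B\,P^2 .
\]
In particular, $P\cdot\Gamma\le\max\{33\chi(\Gamma),\,BP^2\}$ for every integral curve $\Gamma\not\subseteq D$.
\end{thmx}

Both theorems are deduced from a statement on projective surfaces, in which no torus appears.

\begin{thmx}\label{th:C}
Let $A=5\cdot10^5$. There is an effectively computable absolute constant $B'$ such that every minimal surface of general type $X$ over $\kappa$ satisfies
\[
\sum_{\Gamma\,:\;K_X\cdot\Gamma>A(2g(\Gamma)-2)}K_X\cdot\Gamma\ \le\ B'K_X^2 .
\]
If $X$ is a minimal surface of general type over $\kappa(\cC)$, then $h_{K_X}\le A\,d+O(1)$ on the algebraic points outside a proper closed subset.
\end{thmx}

\begin{remark}
The examples in Section \ref{sec:appl} show that neither $48$ nor $33$ can be replaced by a number smaller than $2$, and that the right-hand side in Theorem \ref{th:B} cannot be $o(P^2)$. One expects any slope larger than $2$ to be admissible. We do not prove this. The constants $B$ and $B'$ that we obtain are very large.
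\end{remark}

The proof reduces a given curve modulo $p^{k+1}$, with $k$ fixed and $p$ large, and uses jets with values in Witt vectors. In Section \ref{sec:exist} we construct a polynomial on these jets with a negative twist. Its order $k$ depends only on $c_2/c_1^2$. In Section \ref{sec:vanish} we show that it vanishes to high order along the jets of every curve violating the inequality. With ordinary jets, this would only give a differential equation for the curve. With Witt jets, the zero estimate of Section \ref{sec:zero} bounds the degree of the curve, linearly in the volume. We prove Theorem \ref{th:C} in Section \ref{sec:proj}. In Section \ref{sec:main} we obtain Theorems \ref{th:A} and \ref{th:B} by pulling back along isogenies of $\G_m^2$.

\subsection{Connections with Vojta's conjectures and earlier work}
Vojta's conjecture predicts slope $1+\varepsilon$ for points of bounded degree. For unbounded degree the slope is at least the dimension, as Autissier, Chambert-Loir and Gasbarri observed \cite{ACG}. Bogomolov \cite{Bog} proved that curves of given genus on a surface of general type with $c_1^2>c_2$ form a bounded family. Under the same hypothesis Miyaoka \cite{Mi2} gave an explicit linear bound, whose slope tends to infinity as $c_1^2/c_2\to1$. Theorem \ref{th:C} has no hypothesis on Chern numbers.

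The closest earlier work is the recently announced work of OpenAI on Vojta's conjecture \cite{OAI}, which we know only through the accounts of Guo, Hou and Xie \cite[\S1]{GHX1}, \cite[\S1.4]{GHX2}. According to these, it uses Witt jets to prove a geometric inequality, and places each exceptional curve in a hypersurface of bounded degree. This implies that every surface of general type has finitely many rational and elliptic curves. For curves of genus at most one on a fixed pair, \cite[Theorem 1.3]{GHX2} obtains the sharp coefficient $1$ for the number of boundary points, which we do not attempt here.

The idea of applying Witt jets to this problem therefore belongs to \cite{OAI}, and we expect Sections \ref{sec:exist}--\ref{sec:zero} to overlap with that work in method. We claim no novelty for inequalities whose constants depend on the surface. What is new, to our knowledge, is the absolute slope and the linear bound for the degree of the exceptional set. We use no result from \cite{OAI,GHX1,GHX2}.

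The jet spaces themselves are those of Greenberg \cite{Gr} and Buium \cite{Bu}. The count of sections follows Green--Griffiths \cite{GG} and Demailly \cite{De}, the zero estimate is modelled on Faltings' product theorem \cite{Fa}, and the use of isogenies comes from Pardini \cite{Pa}.

\section{Setting and notation}\label{sec:setting}

\subsection{Heights}
Let $(\cX,\cD)$ be a projective model over $\cC$ of a pair $(X,D)$. An algebraic point $x$ gives a nonsingular curve $\cC_x$, finite of degree $\deg x$ over $\cC$, and a map $\sigma_x\colon\cC_x\to\cX$ that is birational onto its image. If $\cL$ extends a $\Q$-line bundle $L$ on $X$, we put
\[
h_L(x)=\frac{\deg\sigma_x^*\cL}{\deg x},\qquad d(x)=\frac{2g(\cC_x)-2}{\deg x},\qquad N_D^{(1)}(x)=\frac{\#\supp\sigma_x^*\cD}{\deg x}.
\]
Changing the models changes these functions by $O(1)$. We write $a^+=\max\{a,0\}$.

We use the following standard property of Zariski decompositions. If a big divisor on a surface is $\Q$-linearly equivalent to $P'+E$, with $P'$ nef and $E$ effective, then its negative part is at most $E$. Hence its positive part is equivalent to $P'+E'$ with $0\le E'\le E$.

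\subsection{Reduction modulo $p$}
Put $\F=\overline{\F}_p$ and $W=W(\F)$. Any finite collection of varieties, maps and sheaves over $\kappa$ is defined over a smooth $\Z$-algebra $R\subset\kappa$. For every large prime $p$ there is a homomorphism $R\to\F$, and by smoothness it lifts to $W$. A \emph{reduction} is the base change along such a lift. We keep the same names for the objects over $W$, and write $Y_0$ for the special fibre of $Y$.

We always localize $R$ first. We may thus assume that the reduction preserves any given finite list of open properties, such as smoothness, geometric integrality, birationality, ampleness, global generation, and ranks of maps between cohomology groups. Intersection numbers are preserved as well.

\subsection{Witt jets}
Fix $k\ge1$. For an $\F$-algebra $R$, let $W_{k+1}(R)$ be the ring of Witt vectors $a=(a_0,\dots,a_k)=\sum V^j[a_j]$. Give $a_j$ and $b_j$ degree $p^j$. Then $(a\pm b)_j$ is homogeneous of degree $p^j$. The component $(ab)_j$ is homogeneous of degree $p^j$ in $b$, and equals $a_0^{p^j}b_j$ plus terms not involving $b_j,\dots,b_k$. Moreover
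\begin{equation}\label{eq:VV}
V^i[a]\,V^j[b]=V^{i+j}[a^{p^j}b^{p^i}]\qquad(a,b\in R).
\end{equation}

\begin{lemma}\label{lem:ring}
Let $(R_{\le m})_{m\ge0}$ be an increasing multiplicative filtration of $R$ with $\F\subseteq R_{\le0}$. The vectors with $a_j\in R_{\le jp^j}$ for all $j$ form a subring of $W_{k+1}(R)$.
\end{lemma}
\begin{proof}
Sums and differences are handled by homogeneity. Products then follow from \eqref{eq:VV}, because $p^j\cdot ip^i+p^i\cdot jp^j=(i+j)p^{i+j}$.
\end{proof}

Let $Y$ be smooth of relative dimension $n$ over $W$. Its jet space $J(Y)\to Y_0$ represents the functor $R\mapsto Y(W_{k+1}(R))$. A regular function $\varphi$ on $Y$ has Witt components $\varphi_0,\dots,\varphi_k$, which are functions on $J(Y)$. If $y_1,\dots,y_n$ are \'etale coordinates, then $J(Y)=Y_0\times\mathbb A^{nk}$, with fibre coordinates the components $y_{ij}$ of $y_i$ for $1\le j\le k$. This holds because the kernel of $W_{k+1}(R)\to R$ is nilpotent. We give $y_{ij}$ the \emph{weight} $jp^j$, and functions on $Y_0$ weight $0$.

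\begin{lemma}\label{lem:trans}
For $j\ge1$, the component $\varphi_j$ has weight at most $jp^j$, and
\[
\varphi_j=\sum_i\Bigl(\frac{\partial\varphi}{\partial y_i}\Bigr)_0^{p^j}y_{ij}+\bigl(\text{a polynomial in the $y_{ij'}$ with $j'<j$}\bigr).
\]
\end{lemma}
\begin{proof}
Let $\eta$ be the universal point, with coordinates $y_i=[y_{i0}]+v_i$. Let $\eta'$ be the point with the same image in $Y_0$ and coordinates $[y_{i0}]$. It is defined over $W_{k+1}(\cO_{Y_0})$. Taylor's formula with divided derivatives reads $\varphi(\eta)=\sum_a\partial^{(a)}\varphi(\eta')v^a$, so Lemma \ref{lem:ring} bounds the weight. Modulo $V^{j+1}$, adding $V^j[u]$ to $y_i$ adds $(\partial\varphi/\partial y_i)V^j[u]$ to $\varphi$. Now \eqref{eq:VV} gives the formula.
\end{proof}

Consequently the polynomials of weight at most $M$ form a vector bundle $E_M$ on $Y_0$, independent of coordinates. Filter it by the degrees $(e_k,\dots,e_1)$ in the variables with $j=k,\dots,1$, ordered lexicographically. If $\Fr$ is the absolute Frobenius, the graded pieces are
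\begin{equation}\label{eq:graded}
\bigotimes_{j=1}^k\Sym^{e_j}\bigl(\Fr^{j*}\Omega_{Y_0}\bigr),\qquad\sum_jjp^je_j\le M .
\end{equation}

\section{Witt polynomials with a negative twist}\label{sec:exist}

Until the end of Section \ref{sec:proj} we consider two cases at once.
\begin{enumerate}
\item[(I)] $Y=X$ is a minimal surface of general type over $\kappa$. We put $n=2$ and $F=0$.
\item[(II)] $\rho\colon Y\to\cC$ is a smooth projective threefold whose generic fibre is a minimal surface of general type. We put $n=3$, and we let $X$ be a general closed fibre and $F$ its class.
\end{enumerate}
Fix $\tau\ge1$ with $c_2(X)\le\tau K_X^2$. Put $h_k=\sum_{j\le k}1/j$ and $s_k=\sum_{j\le k}1/j^2$, and let
\[
A_n(\tau)=\inf_k\frac{2h_k(nk+2)}{h_k^2-(2\tau-1)s_k},
\]
where $k$ runs over the integers for which the denominator is positive. The values $k=11$ and $k=160000$ give
\begin{equation}\label{eq:numbers}
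A_2(2.01)<32.9,\qquad A_3(2.01)<47.9,\qquad A_2(41)\le A_3(41)<5\cdot10^5 .
\end{equation}
Given $A>A_n(\tau)$, we fix $k$ and a rational number $\delta$, depending only on $n$, $A$ and $\tau$, such that
\begin{equation}\label{eq:delta}
\delta>1/A,\qquad 2\delta h_k(nk+2)<h_k^2-(2\tau-1)s_k .
\end{equation}
Note that $\delta<1$.

\begin{proposition}\label{prop:exist}
There is an integer $b\ge0$, independent of the reduction, such that for all sufficiently large and divisible $M$ \textup(depending on the reduction\textup)
\[
H^0\bigl(Y_0,E_M\otimes\cO(M(bF-\delta K_Y))\bigr)\ne0 .
\]
\end{proposition}

\begin{proof}
Put $\cE=E_M\otimes\cO(-\delta MK_Y)$, $r=\rk E_M$ and $\Omega=\Omega_Y|_X$. In case (II), $\Omega$ is an extension of $\Omega_X$ by $\cO_X$. Its Chern roots are thus the roots $\alpha_1,\alpha_2$ of $\Omega_X$, together with $0$ in case (II).

\smallskip\noindent\textbf{Step 1.} \emph{The Euler characteristic.}
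By \eqref{eq:graded}, a monomial $\prod y_{ij}^{e_{ij}}$ contributes to $\cE|_{X_0}$ the Chern root $M(a_1\alpha_1+a_2\alpha_2-\delta K_X)$, where $a_i=\sum_jp^je_{ij}/M$. As $M\to\infty$, the points $(jp^je_{ij}/M)_{i,j}$ equidistribute in the standard simplex of dimension $N=nk$. The limiting means of $a_i$, $a_i^2$ and $a_1a_2$ are therefore
\[
\frac{h_k}{N+1},\qquad\frac{h_k^2+s_k}{(N+1)(N+2)},\qquad\frac{h_k^2}{(N+1)(N+2)} .
\]
Riemann--Roch gives
\begin{equation}\label{eq:chi}
\lim_M\frac{2\chi(\cE|_{X_0})}{rM^2}=\frac{h_k^2K_X^2+s_k(K_X^2-2c_2(X))}{(N+1)(N+2)}-\frac{2\delta h_k}{N+1}K_X^2+\delta^2K_X^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The second cohomology group.}
In characteristic $0$, take an ample $\Q$-divisor close to $K_X$, and a general curve $\Delta$ in a large multiple of it. Then $(K_X\cdot\Delta)^2/\Delta^2$ is as close to $K_X^2$ as we wish. By Miyaoka's generic semipositivity theorem \cite{Mi1}, $\Omega_X|_\Delta$ is nef, and hence so is $\Omega|_\Delta$. Its twist by a $\Q$-divisor of small degree $\gamma>0$ is ample, and stays ample in the reduction.

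On a curve, nefness is preserved by pull-backs, quotients and tensor products in any characteristic \cite{Ba}. So \eqref{eq:graded} shows that all Harder--Narasimhan slopes of $E_M|_{\Delta_0}$ are at least $-\gamma M$. A bundle $\cG$ on a curve has $h^0(\cG)\le\rk\cG\cdot(\mu_{\max}(\cG)+1)^+$. By Serre duality,
\[
h^2(\cE|_{X_0})\le\sum_{i\ge0}h^0\bigl(\Delta_0,\cE^\vee(K_X-i\Delta)\bigr)
\le rM^2\Bigl(\frac{(\delta K_X\cdot\Delta+\gamma)^2}{2\Delta^2}+o(1)\Bigr).
\]
Choose $\Delta$, and then $\gamma$, so that this cancels the last term of \eqref{eq:chi} up to a small error. By \eqref{eq:delta} there is $c'>0$, independent of the reduction, such that
\begin{equation}\label{eq:lower}
\chi(\cE|_{X_0})-h^2(\cE|_{X_0})\ge c'rM^2
\end{equation}
for large $M$. This settles case (I).

\smallskip\noindent\textbf{Step 3.} \emph{Case \textup{(II)}.}
By \eqref{eq:lower} and semicontinuity, $\rho_*\cE$ has rank at least $c'rM^2$. In characteristic $0$, choose a smooth birational model $Y'\to Y$ on which the pull-back of $\Omega_Y$ has a filtration with line bundle quotients $L_1,L_2,L_3$. The pull-back of $\cE$ is then filtered by $r$ line bundles $\sum m_iL_i-\delta MK_Y$, with $0\le m_i\le M$.

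Each of these has $h^1\le c''M^3$, with $c''$ independent of the reduction. Indeed, the usual proof of this bound writes the $L_i$ and $K_Y$ as differences of smooth very ample divisors and inducts on the dimension, and it uses only finitely many data, which can be chosen over $R$. The Leray spectral sequence gives $h^1(\rho_*\cE)\le h^1(Y_0,\cE)\le c''rM^3$. Riemann--Roch on the base now gives
\[
h^0\bigl(Y_0,\cE(bMF)\bigr)\ge bM\rk\rho_*\cE-h^1(\rho_*\cE)\ge(bc'-c'')rM^3 ,
\]
and we take $b>c''/c'$.
\end{proof}

\section{Vanishing along a curve}\label{sec:vanish}

\subsection{Coordinates and poles}
In case (I) put $H=5K_X$. By \cite{Bom}, $|mK_X|$ is free for $m\ge5$, and $|H|$ is an embedding away from the curves of canonical degree $0$. In case (II) choose $H$ so that $H$ and $K_Y+5H$ are very ample and $H+\delta K_Y-bF$ is ample.

General sections $u_0,\dots,u_n$ of $H$ define a generically finite morphism $Y\to\PP^n$. Let $\Theta$ be the sum of its ramification divisor and of the divisor of $u_0$. Then $\Theta\sim K_Y+(n+2)H$ is globally generated, and $\Theta\sim21K_X$ in case (I). The functions $y_i=u_i/u_0$ are \'etale coordinates on $Y^\circ=Y\setminus\Theta$. Given finitely many curves of positive $H$-degree, we choose the $u_i$ so that all of them meet $Y^\circ$.

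For a point $\eta$ of $Y^\circ$ and a formal vector $t=(t_1,\dots,t_n)$, write $\eta+t$ for the infinitely near point with coordinates $y(\eta)+t$.

\begin{lemma}\label{lem:poles}
Let $U\subseteq Y$ be an affine open set with \'etale coordinates $z_1,\dots,z_n$, on which $\Theta$ has an equation $\theta$.
\begin{enumerate}
\item[(a)] If $\varphi\in\theta^{-m}\cO(U)$, then $\varphi(\eta+\theta(\eta)^5t)\in\theta^{-m}\cO(U)[[t]]$. The same holds on $U_0$.
\item[(b)] For $j\ge1$, the component $z_{lj}$ is a polynomial in the $y_{ij'}$ with $1\le j'\le j$, with coefficients in $\theta_0^{-3j^2p^j}\cO(U_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=(\partial y_i/\partial z_l)$. The vector fields $\partial/\partial y_i$ are regular on $\PP^n$, so $\theta T^{-1}$ is regular. Also $\theta y_i$ is regular, so $\theta^{|a|+1}\partial_z^{(a)}y_i$ is regular.

(a) The equation $y(z+\theta^4\xi)=y(z)+\theta^5t$ can be written as
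\[
\xi+\sum_{|a|\ge2}\theta^{4|a|-4}\,T^{-1}\partial_z^{(a)}y\cdot\xi^a=\theta T^{-1}t .
\]
All coefficients are regular, so the solution $\xi$ has entries in $\cO(U)[[t]]$ and no constant term. Finally $\theta(z+\theta^4\xi)$ is $\theta$ times a unit.

(b) Write the Witt vector $\theta$ as $[\theta_0](1+w)$, where $w_0=0$ and $w_j=\theta_j/\theta_0^{p^j}$. Apply Lemma \ref{lem:ring}, for the filtration by pole order, to $(\theta y_i)\sum_m(-w)^m$. It shows that $y_{ij}$, as a polynomial in the $z_{lj'}$, has poles of order at most $(j+1)p^j$. Now solve the formula of Lemma \ref{lem:trans} for the $z_{lj}$ and use induction on $j$. Inverting $T$ adds $p^j$ to the pole order. A monomial of weight at most $jp^j$ in the earlier components adds at most $3(j-1)jp^j$. The total is at most $3j^2p^j$.
\end{proof}

\subsection{The index}
Now let $\eta\in J(Y^\circ)$, and let the $t_i$ be Witt vectors with formal components $t_{ij}$, $0\le j\le k$. A function $Q$ on $J(Y^\circ)$ has an expansion
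\[
Q(\eta+t)=\sum_\beta Q_\beta(\eta)\,t^\beta .
\]
The \emph{order} of $t^\beta$ is $\|\beta\|=\sum p^j\beta_{ij}$; it should not be confused with the weight. The \emph{index} of $Q$ at $\eta$ is
\[
\ind_\eta Q=\min\{\|\beta\|:Q_\beta(\eta)\ne0\}.
\]
It is finite if $Q\ne0$ and is unchanged by multiplication by a unit, so it makes sense for sections of line bundles. Expanding $Q(\eta+t+t')$ and using the homogeneity of Witt addition, we get
\begin{equation}\label{eq:index}
\ind_\eta Q_\beta\ge\ind_\eta Q-\|\beta\| .
\end{equation}
Let $\Gamma\subset Y$ be a curve in characteristic $0$ that meets $Y^\circ$, and include its normalization $f\colon\widetilde\Gamma\to Y$ in the data to be reduced. The \emph{index along $\Gamma$} is the index at the image of the generic point of $J(\widetilde\Gamma)$.

\begin{proposition}\label{prop:vanish}
Let $\cT$ be a line bundle on $Y_0$, and let $Q$ be a nonzero section of $E_M\otimes\cT$ with index $\sigma$ along $\Gamma$. Then
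\[
-\cT\cdot\Gamma\le M(2g(\Gamma)-2)^++5\sigma\,\Theta\cdot\Gamma .
\]
\end{proposition}

\begin{proof}
Cover $\widetilde\Gamma$ by open sets, each with an \'etale coordinate $z$ and mapping to an open set as in Lemma \ref{lem:poles} on which $\cT$ is trivialized. By Lemma \ref{lem:poles}(a), the formal map
\[
\Phi(z,t)=f(z)+\theta(f(z))^5\,t
\]
is regular, even over $\Theta$. Substitute Witt vectors for $z$ and $t$. Then $\Phi^*Q$ is a power series in the $t_{ij}$, whose coefficients are polynomials in the components $z_1,\dots,z_k$ of $z$, with regular coefficients. These polynomials have weight at most $M$, by Lemmas \ref{lem:ring} and \ref{lem:trans} applied with the $t_{ij}$ of weight $0$.

At the generic point, multiplication of $t$ by $\theta^5$ is an invertible substitution preserving the order. Hence the terms of lowest order in $\Phi^*Q$ have order $\sigma$. Among them, take the lexicographically largest monomial $t^\beta z^\alpha$, where
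\[
t_{1k}>\dots>t_{nk}>t_{1,k-1}>\dots>t_{n0}>z_k>\dots>z_1 .
\]

Consider a change of the local data. Changing $\theta$ multiplies $t$ by a unit $u$ on the curve. This preserves orders, and replaces $t_{ij}$ by $u_0^{p^j}t_{ij}$ plus a polynomial in smaller variables. By Lemma \ref{lem:trans}, changing $z$ to $z'$ replaces $z_j$ by $(dz/dz')^{p^j}z'_j$ plus a polynomial in smaller variables. Changing the trivialization of $\cT$ multiplies the part of lowest order by the transition function of $f^*\cT$.

So $(\alpha,\beta)$ is the same in all charts, and the coefficients of $t^\beta z^\alpha$ glue to a nonzero regular section of
\[
f^*\cT\otimes f^*\cO(5\sigma\Theta)\otimes\omega_{\widetilde\Gamma_0}^{\otimes a},\qquad a=\sum_jp^j\alpha_j\in[0,M].
\]
The degree of this line bundle is therefore nonnegative.
\end{proof}

\section{A zero estimate}\label{sec:zero}

For $0<\varepsilon\le1$ put
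\[
m=n(k+1)=\dim J(Y^\circ),\qquad c_k=3k+7,\qquad C_0=m!\,c_k^n\Bigl(\frac{m+1}{\varepsilon}\Bigr)^m .
\]
Note that $C_0$ depends only on $n$, $k$ and $\varepsilon$.

\begin{proposition}\label{prop:zero}
Suppose that $p>C_0$ and $p^k\mid M$. Let $Q$ be a nonzero section of $E_M\otimes H^{\otimes M}$ with index at least $\varepsilon M$ along each of the distinct curves $\Gamma_1,\dots,\Gamma_s$. Then the reduction of each $\Gamma_i$ lies in an integral subvariety $Z_0\subsetneq Y_0$ with
\[
\Theta^{\dim Z_0}\cdot Z_0\le C_0\,\Theta^n .
\]
If $n=2$, then moreover $\sum_i\Theta\cdot\Gamma_i\le m^2C_0\,\Theta^2$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The degrees of the $Q_\beta$.}
Divide $Q$ by $u_0^M$ and write it as $\sum g_\alpha y^\alpha$, where the $y^\alpha$ are monomials of weight at most $M$ in the $y_{ij}$ with $j\ge1$. By Lemma \ref{lem:poles}(b), the poles of $g_\alpha$ are bounded by $(3k+1)M\Theta$.

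Let $\|\beta\|\le M$. Then $Q_\beta$ is a linear combination of products of two factors. The first is a divided derivative $\partial_y^{(a)}g_\alpha$ with $|a|\le M$. The second is a monomial $\prod_{j\ge0}y_{ij}^{e_{ij}}$ with $\sum p^je_{ij}\le M$. By Lemma \ref{lem:poles}(a), differentiation adds at most $5M\Theta$ to the poles, and the $y_{i0}$ add at most $M\Theta$. So $Q_\beta$ is a section of the globally generated line bundle
\[
\cL=\cO(c_kM\Theta)\boxtimes\mathop{\boxtimes}_{i,\,j\ge1}\cO(M/p^j)
\quad\text{on}\quad Y_0\times(\PP^1)^{nk}\supset J(Y^\circ),
\]
and
\begin{equation}\label{eq:vol}
\cL^m=\frac{m!}{n!}\,(c_kM)^n\,\Theta^n\prod_{j\ge1}(M/p^j)^n .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{A stable component.}
Fix $\Gamma=\Gamma_i$ and put $\lambda=\varepsilon M/(m+1)$. For $1\le\nu\le m+1$, let $Z(\nu)\subsetneq J(Y^\circ)$ be the locus where the index is at least $\nu\lambda$. It is the zero set of the $Q_\beta$ with $\|\beta\|<\nu\lambda$, and it contains the part of the image of $J(\widetilde\Gamma)$ lying over $Y^\circ$.

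Choose nested irreducible components of the $Z(\nu)$ containing this image. For dimension reasons two consecutive ones coincide. We obtain $\nu\le m$ and a component $Z$ of $Z(\nu)$ that is contained in $Z(\nu+1)$. By \eqref{eq:index}, the equations of $Z(\nu)$ have index at least $\lambda$ at every point of $Z$.

Let $e(Z)$ be the length along $Z$ of the complete intersection of $\operatorname{codim}Z$ general linear combinations of these equations. B\'ezout's inequality, in the form used in \cite[\S2]{Fa}, gives
\begin{equation}\label{eq:bezout}
\sum_Ze(Z)\,\bigl(\cL^{\dim Z}\cdot\overline Z\bigr)\le\cL^m ,
\end{equation}
where $Z$ runs over the components of $Z(\nu)$ of a given dimension. To see this, intersect with the general combinations one at a time, and at each stage discard the components that contain none of these $Z$.

\smallskip\noindent\textbf{Step 3.} \emph{The multiplicity of $Z$.}
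The translation-invariant vector fields $\partial_{ij}=\partial/\partial t_{ij}|_{t=0}$ form a frame of the tangent bundle of $J(Y^\circ)$. Let $T_j$ be the span of $\partial_{1j},\dots,\partial_{nj}$. At a general point $\eta\in Z$, define $r_0,\dots,r_k$ by
\[
r_0+\dots+r_j=\dim\bigl(T_\eta Z\cap(T_0\oplus\dots\oplus T_j)\bigr).
\]
Then $T_\eta Z$ has a complement spanned by some of the $\partial_{ij}$, with exactly $n-r_j$ of them in $T_j$. The corresponding coordinates $t_{ij}$ parametrize a formal slice through $\eta$ transverse to $Z$.

A complete intersection is Cohen--Macaulay, so $e(Z)$ is the colength of its equations on this slice. There they have order at least $\lambda$. The substitution $t_{ij}=v_{ij}^{p^j}$ is flat of degree $\prod p^{j(n-r_j)}$, and turns them into series of multiplicity at least $\lambda$. Hence
\begin{equation}\label{eq:mult}
e(Z)\ge\lambda^{m-\dim Z}\prod_jp^{-j(n-r_j)} .
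\end{equation}

\smallskip\noindent\textbf{Step 4.} \emph{The degree of $Z$.}
Let $Z_j$ be the closure of the image of $Z$ under the projection that forgets the components beyond the $j$-th. In particular $\Gamma_0\subseteq Z_0\subseteq Y_0$. Define $d_0,\dots,d_k$ by $d_0+\dots+d_j=\dim Z_j$. For each $j\ge1$, choose $d_j$ of the $y_{ij}$ that form a transcendence basis of $\F(Z_j)$ over $\F(Z_{j-1})$. They give a generically finite dominant map from $Z$ to $Z_0\times(\PP^1)^{d_1+\dots+d_k}$, so
\begin{equation}\label{eq:deg}
\cL^{\dim Z}\cdot\overline Z\ge(c_kM)^{d_0}\,(\Theta^{d_0}\cdot Z_0)\prod_{j\ge1}(M/p^j)^{d_j}.
\end{equation}

The differential of the $j$-th projection is injective on $T_0\oplus\dots\oplus T_j$. Therefore $r_0+\dots+r_j\le d_0+\dots+d_j$, with equality for $j=k$. It follows that the integer
\[
\iota=\sum_jj(r_j-d_j)
\]
is nonnegative, and vanishes only if $r_j=d_j$ for all $j$. No separability is needed here. Combining \eqref{eq:vol}, \eqref{eq:mult} and \eqref{eq:deg}, we find
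\begin{equation}\label{eq:key}
\frac{e(Z)\,(\cL^{\dim Z}\cdot\overline Z)}{\cL^m}\ge\frac{p^{\iota}\,\Theta^{d_0}\cdot Z_0}{C_0\,\Theta^n}.
\end{equation}
By \eqref{eq:bezout} the left-hand side is at most $1$. This gives the degree bound for $Z_0$.

\smallskip\noindent\textbf{Step 5.} \emph{$Z_0$ is a proper subvariety.}
Suppose that $Z_0=Y_0$. Then \eqref{eq:key} gives $p^\iota\le C_0<p$, so $\iota=0$ and $r_0=d_0=n$. Thus $Z$ is tangent to all the $\partial_{i0}$. Its ideal is preserved by these derivations, hence by their $p$-th powers.

We claim that $\partial_{ij}^p=\partial_{i,j+1}$ for $j<k$. The derivation $\partial_{ij}^p$ is invariant and homogeneous of degree $-p^{j+1}$, so it is a constant multiple of $\partial_{i,j+1}$. The addition law gives $\partial_{ij}y_{ij}=1$ and $\partial_{ij}y_{i,j+1}=-y_{ij}^{p-1}$. So $\partial_{ij}^py_{i,j+1}=-(p-1)!=1$, proving the claim. Hence $Z$ is tangent to every $\partial_{ij}$, which contradicts $Z\ne J(Y^\circ)$.

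Finally, if $n=2$ then $Z_0=\Gamma_0$, so distinct curves give distinct $Z$. There are at most $m^2$ possible pairs $(\nu,\dim Z)$. For each of them, sum \eqref{eq:key} and use \eqref{eq:bezout}.
\end{proof}

\section{Projective surfaces of general type}\label{sec:proj}

For a minimal surface of general type, Noether's inequality gives $c_2\le5K^2+36\le41K^2$. In view of \eqref{eq:numbers}, Theorem \ref{th:C} is the case $\tau=41$ of the next two theorems.

\begin{theorem}\label{th:split}
Let $\tau\ge1$ and $A>A_2(\tau)$. There is an effectively computable $B(A,\tau)$ such that, for every minimal surface of general type $X$ over $\kappa$ with $c_2\le\tau K_X^2$, the curves with $K_X\cdot\Gamma>A(2g(\Gamma)-2)^+$ have total canonical degree at most $B(A,\tau)K_X^2$.
\end{theorem}

\begin{proof}
Fix $k$ and $\delta$ as in \eqref{eq:delta}, and put $\varepsilon=(\delta-1/A)/105$. Let $\Gamma_1,\dots,\Gamma_s$ be distinct curves as in the statement. Choose $\Theta$ containing none of them, and a reduction with $p>C_0$. Proposition \ref{prop:exist} gives a nonzero section $Q$ of $E_M\otimes\cO(-\delta MK_X)$. By Proposition \ref{prop:vanish}, its index $\sigma_i$ along $\Gamma_i$ satisfies
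\[
\delta M\,K_X\cdot\Gamma_i\le\frac MA\,K_X\cdot\Gamma_i+105\,\sigma_i\,K_X\cdot\Gamma_i .
\]
So $\sigma_i\ge\varepsilon M$. Multiply $Q$ by a nonzero section of $(5+\delta)MK_X$ and apply Proposition \ref{prop:zero}. We get $\sum K_X\cdot\Gamma_i\le21m^2C_0K_X^2$.
\end{proof}

\begin{theorem}\label{th:nonsplit}
Let $\tau\ge1$ and $A>A_3(\tau)$. If a minimal surface of general type over $\kappa(\cC)$ has $c_2\le\tau K^2$, then $h_K\le A\,d+O(1)$ on the algebraic points outside a proper closed subset.
\end{theorem}

\begin{proof}
Choose a smooth projective model $Y$, so that we are in case (II). An algebraic point $x$ gives a curve $\Gamma\subset Y$ with $F\cdot\Gamma=\deg x\ge1$. It suffices to find a constant $c$ such that
\begin{equation}\label{eq:goal}
K_Y\cdot\Gamma\le A(2g(\Gamma)-2)^++c\,F\cdot\Gamma
\end{equation}
for all horizontal curves outside a proper closed subset. Curves of bounded $\Theta$-degree satisfy this for large $c$.

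\smallskip\noindent\textbf{Step 1.} \emph{A curve violating \eqref{eq:goal} lies on a surface of bounded degree.}
Since $K_Y$ is big on the generic fibre, there are $c_1,c_2>0$ with $\Theta\cdot\Gamma\le c_1K_Y\cdot\Gamma+c_2F\cdot\Gamma$ for all horizontal $\Gamma$ outside a fixed divisor. Take $c\ge A(b+1)$, and suppose that such a curve violates \eqref{eq:goal}. Then
\[
(\delta K_Y-bF)\cdot\Gamma-(2g(\Gamma)-2)^+\ge(\delta-1/A)K_Y\cdot\Gamma+F\cdot\Gamma\ge5\varepsilon\,\Theta\cdot\Gamma
\]
for some $\varepsilon\in(0,1]$ independent of $\Gamma$. Put $e=\lfloor C_0\Theta^3\rfloor$. Choose a reduction with $p>C_0$ that preserves the dimension of the kernel of
\[
H^0(Y,e\Theta)\to H^0(\widetilde\Gamma,f^*(e\Theta)).
\]

By Proposition \ref{prop:vanish}, the section given by Proposition \ref{prop:exist} has index at least $\varepsilon M$ along $\Gamma$. Multiply it by a nonzero section of $M(H+\delta K_Y-bF)$. By Proposition \ref{prop:zero}, $\Gamma_0$ lies in a proper subvariety of $\Theta$-degree at most $e$. Such a subvariety is cut out by hypersurfaces of degree $e$ in the embedding given by $\Theta$. So the kernel above is nonzero, and $\Gamma$ lies in a member of $|e\Theta|$ in characteristic $0$.

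\smallskip\noindent\textbf{Step 2.} \emph{Curves on surfaces of bounded degree.}
The horizontal components $S$ of members of $|e\Theta|$ form finitely many families. By noetherian induction we may assume that each family has a simultaneous resolution $\widetilde S\to S$. We add to the exceptional set the closures of the families that do not dominate $Y$.

For a general member of a dominant family, the normal sheaf of $\widetilde S\to Y$ has a non-torsion section, so $K_{\widetilde S}-K_Y|_{\widetilde S}$ is effective. By a further noetherian induction we may assume this for all members. We may also assume that $K_Y\cdot F\cdot S>0$, after adding the $(-2)$-curves of the generic fibre to the exceptional set. The components of a general fibre of $\widetilde S\to\cC$ then have genus at least $2$.

Let $S'$ be the relatively minimal model of $\widetilde S$. Its numerical invariants are bounded, and so are the multiplicities in the vertical divisor $K_{\widetilde S}-K_{S'}$. Except for curves of bounded degree, every horizontal $\Gamma\subset S$ thus lifts to $\widetilde S$ and satisfies
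\[
K_Y\cdot\Gamma\le K_{S'}\cdot\Gamma+c_3F\cdot\Gamma ,
\]
with $c_3$ independent of $S$ and $\Gamma$.

Pull back $S'$ and $\Gamma$ by a double cover of $\cC$ branched at $2a$ general points. The resulting surface $S''$ and curve $\Gamma''$ satisfy
\begin{gather*}
K_{S''}^2=2K_{S'}^2+4aK_{S'}\cdot F,\qquad c_2(S'')=2c_2(S')+2aK_{S'}\cdot F,\\
K_{S''}\cdot\Gamma''=2(K_{S'}+aF)\cdot\Gamma,\qquad2g(\Gamma'')-2=2(2g(\Gamma)-2)+2aF\cdot\Gamma .
\end{gather*}
The relative canonical class of $S'$ is nef. So for one large value of $a$, all the $S''$ are minimal of general type, with $c_2\le K^2$ and with $K^2$ bounded. Since $A>A_2(1)$, Theorem \ref{th:split} shows that $K_{S''}\cdot\Gamma''$ is either bounded or at most $A(2g(\Gamma'')-2)^+$. In both cases \eqref{eq:goal} holds after enlarging $c$.
\end{proof}

\section{Lang--Vojta for ramified covers of $\G_m^2$}\label{sec:main}

Let $(X,D)$ be a cover of log general type, for the moment over an algebraically closed field of characteristic $0$. Put $U=X\setminus D$ and $L=K_X+D$. Blowing up points of $D$ replaces $P$ by its pull-back. So we may assume that $\pi$ extends to a morphism $X\to\PP^2$, and we now write $H=\pi^*\cO(1)$.

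Let $\ell>\deg\pi$ be a prime, and let $U_\ell\to U$ be the pull-back of the $\ell$-th power map of $\G_m^2$. It is \'etale of degree $\ell^2$, and connected because $\ell\nmid\deg\pi$. Choose a smooth compactification $Y_\ell$ of $U_\ell$, with normal crossings boundary $D_\ell$, on which the two projections extend to morphisms $q\colon Y_\ell\to X$ and $\pi_\ell\colon Y_\ell\to\PP^2$. Then $H_\ell=\pi_\ell^*\cO(1)$ satisfies $\ell H_\ell\sim q^*H$.

\begin{lemma}\label{lem:cover}
There is $c_0>0$ such that, for all large $\ell$, the surface $Y_\ell$ is of general type and its minimal model $\mu\colon Y_\ell\to X_\ell$ has the following properties.
\begin{enumerate}
\item[(a)] $\mu^*K_{X_\ell}\sim_\Q(1-c_0/\ell)\,q^*P+E$ with $E$ effective. Given finitely many curves $\Gamma\not\subseteq D$ with $P\cdot\Gamma>0$, we can choose $E$ so that none of its components maps onto one of them.
\item[(b)] $(1-c_0/\ell)^2\ell^2P^2\le K_{X_\ell}^2\le\ell^2P^2$.
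\item[(c)] $c_2(X_\ell)\le2.01\,K_{X_\ell}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the logarithmic ramification formula, $K_{Y_\ell}+D_\ell-q^*L$ is effective, $q$-exceptional and supported on $D_\ell$. This gives the upper bound in (b).

Since $U_\ell\to\G_m^2$ is finite, $\pi_\ell$ maps $D_\ell$ into the three coordinate lines. So $3H_\ell-D_\ell$ is equivalent to an effective divisor supported on $D_\ell$. Hence $K_{Y_\ell}$ is equivalent to $q^*(L-3H/\ell)$ plus an effective divisor supported on $D_\ell$.

For large $c_0$, the class $c_0P-3H$ is the sum of an ample class and an effective divisor whose components have $P$-degree $0$. The components of the negative part of $L$ also have $P$-degree $0$. Thus $K_{Y_\ell}\sim_\Q(1-c_0/\ell)q^*P+E'$, where $E'$ is effective and avoids the given curves as in (a). The positive part of $K_{Y_\ell}$ is $\mu^*K_{X_\ell}$, so (a) and the lower bound in (b) follow.

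For (c) we argue as in \cite{Pa}. A general pencil of lines gives, after blowing up its base points, a fibration of $Y_\ell$ over $\PP^1$ with connected fibres. Their genus $\gamma$ is given by
\[
2\gamma-2=(K_{Y_\ell}+H_\ell)\cdot H_\ell ,
\]
which lies between two positive multiples of $\ell$. The relative canonical class $\omega$ of the relatively minimal model is nef, so
\[
\omega^2\le\vol(K_{Y_\ell}+2H_\ell)\le\ell^2\vol(L+2H/\ell)=\ell^2(P^2+o(1)).
\]
The slope inequality \cite{Xi} states that $\omega^2\ge(4-4/\gamma)(\chi(\cO_{Y_\ell})+\gamma-1)$. With (b), this gives $\chi(\cO_{X_\ell})\le(\tfrac14+o(1))K_{X_\ell}^2$. Now use Noether's formula $c_2=12\chi(\cO)-K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Put $B=B(32.9,\,2.01)$, which is defined by \eqref{eq:numbers}. Let $\Gamma_1,\dots,\Gamma_s$ be distinct curves with $P\cdot\Gamma_i>33\chi(\Gamma_i)$. Each has a nonconstant unit, so $\chi(\Gamma_i)\ge0$.

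Let $\Gamma'\subset Y_\ell$ be the closure of a component of $q^{-1}(\Gamma_i\cap U)$, and let $e$ be its degree over $\Gamma_i$. As $q$ is \'etale over $U$, we have $2g(\Gamma')-2\le e\chi(\Gamma_i)$. For large $\ell$, Lemma \ref{lem:cover}(a) gives
\[
\mu^*K_{X_\ell}\cdot\Gamma'\ge(1-c_0/\ell)\,e\,P\cdot\Gamma_i>32.9\,(2g(\Gamma')-2)^+ .
\]
Over each $\Gamma_i$ the degrees $e$ add up to $\ell^2$. By Theorem \ref{th:split} and Lemma \ref{lem:cover}(b), (c),
\[
(1-c_0/\ell)\,\ell^2\sum_iP\cdot\Gamma_i\le BK_{X_\ell}^2\le B\ell^2P^2 .
\]
Divide by $\ell^2$ and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
A finite extension of $\kappa(\cC)$ changes the terms of the inequality only by a common factor and bounded amounts, so we make such extensions freely. Fix $\ell$ as in Lemma \ref{lem:cover} with $47.9\le48(1-c_0/\ell)$.

Let $x$ be an algebraic point of $U$, let $\pi(x)=(u,v)$, and let $y\in U_\ell$ lie over $x$. The function field of $\cC_y$ is obtained from that of $\cC_x$ by adjoining $\ell$-th roots of $u$ and $v$. The zeros and poles of $u$ and $v$ lie in $\supp\sigma_x^*\cD$ or over a fixed finite subset of $\cC$. By Riemann--Hurwitz,
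\[
d(y)\le d(x)+N_D^{(1)}(x)+O(1).
\]
For $x$ outside a proper closed subset, Lemma \ref{lem:cover}, Theorem \ref{th:nonsplit} and \eqref{eq:numbers} give
\[
(1-c_0/\ell)\,h_P(x)\le h_{K_{X_\ell}}(\mu(y))+O(1)\le47.9\,d(y)+O(1).
\]
Since $d\ge-2$, the theorem follows.
\end{proof}

\section{Applications and examples}\label{sec:appl}

We first treat the plane complements of \cite[Theorem B]{CT}.

\begin{corollary}
Let $D\subset\PP^2$ be a normal crossings curve of degree $e\ge4$ with at least three components.
\begin{enumerate}
\item If $D$ is defined over $\kappa(\cC)$, then $(e-3)h_{\cO(1)}\le48(d+N_D^{(1)})+O(1)$ outside a proper closed subset.
\item If $D$ is defined over $\kappa$, then $(e-3)\deg\Gamma\le33\chi(\Gamma)$ for all curves $\Gamma\not\subseteq D$, with exceptions of total degree at most $B(e-3)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write the equation of $D$ as a product of three nonconstant factors. They have no common zero, so suitable powers of them define a finite map $\PP^2\setminus D\to\G_m^2$. After blowing up the nodes, $P$ is the pull-back of $\cO(e-3)$.
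\end{proof}

The last two examples justify the claims of optimality. The first is of the type considered in \cite{ACG}.

\begin{example}[The slope is at least $2$]
Let $U=(\PP^1\setminus\{0,1,\infty\})^2\subset\PP^1\times\PP^1$, so that $P=\cO(1,1)$. The map $x\mapsto x(x-1)$ on each factor makes $U$ finite over $\G_m^2$. Let $\lambda$ be the modular lambda function. For an odd prime $\ell$, the points $(\lambda(z),\lambda(\ell z))$ describe a curve $\Gamma_\ell$ whose normalization is \'etale of degree $\ell+1$ over both factors of $U$. Hence
\[
P\cdot\Gamma_\ell=2(\ell+1)=2\chi(\Gamma_\ell).
\]
So Theorem \ref{th:B} fails for every slope smaller than $2$.

Setting the first coordinate equal to $t^N$ gives algebraic points of $\Gamma_\ell$ over $\kappa(t)$. They satisfy $h_P=2(d+N^{(1)}_D)\ge N$. As the union of the $\Gamma_\ell$ is dense, Theorem \ref{th:A} also fails for every slope smaller than $2$.
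\end{example}

\begin{example}[The dependence on the volume is at least linear]
Let $e\ge4$, and let $\Gamma=\{G=0\}$ be the plane curve of degree $e$ parametrized birationally by $(t^e:(1-t)^e:1)$. It meets $xyz=0$ only at $t=0,1,\infty$, where it is smooth. By Bertini's theorem, $\Gamma'=\{G+a\,xyz^{e-2}=0\}$ is smooth for general $a$. The surface $U=\G_m^2\setminus\Gamma'$ is closed in $\G_m^3$, so a general monomial projection makes it finite over $\G_m^2$.

Let $(X,D)$ be a log resolution over $\PP^2$ with $X\setminus D=U$. Since $\Gamma'$ is smooth, $K_X+D$ is the pull-back of $\cO(e-3)$ plus an effective divisor supported on $D$. Its push-forward to $\PP^2$ has degree $e$. Therefore
\[
\chi(\Gamma)=1,\qquad P\cdot\Gamma\ge e(e-3),\qquad P^2\le e^2 .
\]
Whatever the slope, $\Gamma$ is exceptional for large $e$, and $P\cdot\Gamma\ge(1-3/e)P^2$.

Consider the best constant $C$ for which $P\cdot\Gamma\le C\max\{1,\chi(\Gamma)\}$ holds for all curves on all covers over $\kappa$ of volume at most $v$. This example and Theorem \ref{th:B} show that $C$ has order exactly $v$ as $v\to\infty$.
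\end{example}

\end{document}
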